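\documentclass[11pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\def\F{\mathbb F}
\def\E{\mathbb E}
\def\Tr{\mathrm{Tr}}
\def\ts{\mathsf s}
\def\tg{\mathsf t}
\def\tf{\mathsf f}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Optimal exponents for product decompositions of quasirandom groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nikolov and Pyber showed that $B^3=G$ whenever $|B|>|G|/k^{1/3}$, where $k$ is the least degree of a non-trivial representation of $G$. We prove that in alternating groups and simple classical groups of large rank it is enough that $|B|\ge |G|/P^{1-\varepsilon}$, where $P>k$ is the least index of a proper subgroup. This exponent is optimal. We also show that the largest product-free subsets of these groups have size $|G|/P^{1/2+o(1)}$.

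For general groups, however, the exponent $1/3$ cannot be improved. For infinitely many $q$ we construct product-free subsets of $G=PSL(2,q)$ of size $c|G|^{8/9}$, which matches the upper bound of Gowers.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

A subset of a group is \emph{product-free} if it contains no $x,y,z$ with $xy=z$. For a finite group $G$ let $\alpha(G)$ be the largest size of such a subset. Write $k=k(G)$ for the least degree of a non-trivial complex representation and $P(G)$ for the least index of a proper subgroup, so that $P(G)>k$. The letter $c$ stands for a positive absolute constant in the estimates of this section.

Gowers \cite{Gow} proved that $\alpha(G)\le |G|/k^{1/3}$. Nikolov and Pyber \cite{NP} deduced from his work that
\begin{equation}\label{trick}
|B|>|G|/k^{1/3}\quad\Longrightarrow\quad B^3=G,
\end{equation}
a statement now known as the Gowers trick. For $PSL(n,q)$ it applies to sets of density about $q^{-(n-1)/3}$. In the other direction Kedlaya \cite{Ke1} showed that $\alpha(G)\ge c|G|/P(G)^{1/2}$. Together with the Jordan type theorem of \cite{NP} this gives, for perfect groups,
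\begin{equation}\label{range}
c|G|/k\le\alpha(G)\le |G|/k^{1/3}.
\end{equation}

More is known for alternating groups. The work of Eberhard \cite{Eb} gives $B^3=\mathrm{Alt}(n)$ for sets of density at least $n^{-1/2}(\log n)^{O(1)}$, and Keevash, Lifshitz and Minzer \cite{KLM} determined the largest product-free subsets. Much sparser sets can be handled if they are assumed to be pseudorandom (``global''). This was done by Keevash and Lifshitz \cite{KeL} for $\mathrm{Alt}(n)$ and by Evra, Kindler and Lifshitz \cite{EKL} for $SL(n,q)$. For arbitrary subsets of classical groups we know of no earlier improvement of the exponent in \eqref{trick}.

Our main result is the following.

\begin{thm}\label{main}
For every $\varepsilon>0$ there is $n_0$ with the following property. Let $L$ be an alternating group of degree at least $n_0$, or a simple classical group of dimension at least $n_0$ over any finite field, and let $B\subseteq L$.
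\begin{itemize}
\item[\rm(i)] If $|B|\ge |L|/P(L)^{1-\varepsilon}$, then $B^3=L$.
\item[\rm(ii)] If $|B|\ge |L|/P(L)^{1/2-\varepsilon}$, then $B^{\pm1}B^{\pm1}B^{\pm1}=L$ for every choice of signs.
\end{itemize}
\end{thm}

Both exponents are best possible. For (i) take a largest proper subgroup. For (ii) take Kedlaya's product-free set, for which $1\notin BBB^{-1}$. In $PSL(n,q)$ the density $q^{-(n-1)/3}$ is thus replaced by $q^{-(1-\varepsilon)n}$, and in $\mathrm{Alt}(n)$ the density $n^{-1/2+o(1)}$ is replaced by $n^{-1+\varepsilon}$.

Part (ii) and Kedlaya's bound give the following.

\begin{cor}\label{pf}
If $L$ is a simple classical group whose dimension tends to infinity, then $\alpha(L)=|L|/P(L)^{1/2+o(1)}$. In particular $\alpha(L)=|L|/k^{1+o(1)}$ for $L=PSp(2m,3)$. \hfill$\square$
\end{cor}

So the lower bound in \eqref{range} has the right exponent. One may hope that the exponent $1/3$ in \eqref{trick} and \eqref{range} can be improved for all groups. Kedlaya \cite{Ke2} and Eberhard \cite{Eb} showed that Gowers' estimates are sharp for three different sets, and the case of a single set is left open in \cite{Ke2}. We show that no improvement is possible.

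\begin{thm}\label{sharp}
Let $r$ be an odd prime power and let $G$ be $Sp(6,r)$ or $SL(2,r^3)$. There is a subset $B=B^{-1}$ of $G$ with $1\notin B^3$ and
\[
|B|\ge\bigl(\tfrac14-o(1)\bigr)|G|/r\qquad(r\to\infty).
\]
If $r\equiv1\pmod4$, the same holds in $PSp(6,r)$ and $PSL(2,r^3)$.
\end{thm}

All these groups have $k=(r^3\pm1)/2$, and such a set $B$ is product-free. For $G=PSL(2,q)$ the known bounds on $\alpha(G)$ were of order $|G|^{5/6}$ and $|G|^{8/9}$, see \cite{Ke2}. We obtain the following.

\begin{cor}
If $G=PSL(2,q)$, where $q\equiv1\pmod 4$ is a cube, then $\alpha(G)$ has order of magnitude $|G|^{8/9}$. \hfill$\square$
\end{cor}

Theorem~\ref{sharp} is elementary and is proved in Section~\ref{s:small}. Sections~\ref{s:global} and~\ref{s:main} contain the proof of Theorem~\ref{main}. Its analytic input is the theory of global hypercontractivity \cite{ElKL,EKL,FKLM}, which we carry over to all classical groups in the Appendix. Passing to cosets in which a set becomes global is a standard device, see \cite{KeL,EKL} and the spread approximations of \cite{KZ}. The main difficulty here is to find three such cosets that fit together.

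We do not remove the $\varepsilon$ from Theorem~\ref{main}, and we do not determine $\alpha(PSL(2,p))$ for prime $p$. See Section~\ref{s:rem}.

\section{Groups of bounded rank}\label{s:small}

\renewcommand{\thethm}{\thesection.\arabic{thm}}
\setcounter{thm}{0}

Let $(V,\omega)$ be a $6$-dimensional symplectic space over $\F_r$ and let $\chi$ be the quadratic character of $\F_r$. An \emph{orientation} of a Lagrangian (totally isotropic $3$-space) $L$ is a non-zero element of $\Lambda^3L$.

Suppose that oriented Lagrangians $L,M$ meet in a line. Choose bases $u,u_1,u_2$ and $u,v_1,v_2$ whose wedge products are the orientations, and put
\[
s(L,M)=\chi\bigl(\det(\omega(u_i,v_j))_{i,j=1,2}\bigr)\in\{\pm1\}.
\]
Rescaling $u$ changes the determinant by a square, so $s$ is well defined. It is symmetric and $Sp(V)$-invariant. Multiplying one orientation by $\lambda$ multiplies $s$ by $\chi(\lambda)$.

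The next lemma is a degenerate case of the classical relation between such signs and the Maslov index (see \cite{LV}). We prove it directly.

\begin{lem}\label{maslov}
If oriented Lagrangians $L_1,L_2,L_3$ meet pairwise in lines and $L_1\cap L_2\cap L_3=0$, then $s(L_1,L_2)s(L_2,L_3)s(L_3,L_1)=\chi(-1)$.
\end{lem}

\begin{proof}
Take indices modulo $3$ and let $x_i$ span $L_{i+1}\cap L_{i+2}$. Then $x_i\notin L_i=L_i^\perp$, and $x_i$ is orthogonal to $x_{i+1},x_{i+2}$. So $L_i$ has a basis $x_{i+1},x_{i+2},y_i$ with $\omega(x_i,y_i)=1$.

The product does not depend on the orientations, so we may use those given by these bases. To compute $s(L_1,L_2)$ take the bases $x_3,y_1,x_2$ and $x_3,x_1,y_2$. The matrix is $\left(\begin{smallmatrix}-1&*\\0&1\end{smallmatrix}\right)$, so $s(L_1,L_2)=\chi(-1)$. By cyclic symmetry the other two signs are the same.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
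Put $q=r^3$, $V=\F_q^2$ and $\omega=\Tr\circ\det$, where $\Tr$ is the trace to $\F_r$. Then $SL(2,q)\le Sp(V)$, and both groups are transitive on non-zero vectors. Fix an orientation of the Lagrangian $L=(\ker\Tr)\times\F_r$, and let $\Gamma$ be the set of $g\in G$ for which $L\cap gL$ is a line.

We claim that $\Gamma$ has density $(1+o(1))/r$. For $Sp(V)$ this holds because $r^3(r^2+r+1)$ of the $(r+1)(r^2+1)(r^3+1)$ Lagrangians meet $L$ in a line.

Next let $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL(2,q)$ with $c\ne0$. Then $g(x,y)=(x',y')$ if and only if $x=(y'-dy)/c$ and $x'=(ay'-y)/c$. Hence $g\in\Gamma$ exactly when
\[
\begin{pmatrix}\Tr(a/c)&\Tr(1/c)\\ \Tr(1/c)&\Tr(d/c)\end{pmatrix}
\]
has rank one. The triple $(a/c,1/c,d/c)$ runs once through $\F_q\times\F_q^\times\times\F_q$, and $r^2-1$ of the $r^3$ symmetric matrices have rank one. The claim follows.

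For $g\in\Gamma$ put
\[
s(g)=\chi(-1)s(L,gL),\qquad \ell^+(g)=L\cap gL,\qquad \ell^-(g)=L\cap g^{-1}L,
\]
where $g$ transports the orientation. Inversion preserves $s(g)$ and interchanges $\ell^+$ and $\ell^-$. If $\lambda\in\F_r$ is a non-square, then $\mathrm{diag}(\lambda,\lambda^{-1})$ acts on $L$ with determinant $\lambda$, so right multiplication by it reverses $s$. Thus $s=-1$ on half of $\Gamma$.

If $\ell^+(g)=\ell^-(g)$, then $g$ fixes a line of $L$, and such $g$ have density $O(r^{-3})$. Colour the lines of $L$ at random with two colours. For some colouring the set
\[
B=\{g\in\Gamma:\ s(g)=-1,\ \ell^+(g)\text{ and }\ell^-(g)\text{ have different colours}\}
\]
has density at least $(\frac14-o(1))/r$. Clearly $B=B^{-1}$.

Suppose that $abc=1$ with $a,b,c\in B$. If $L\cap aL\cap abL=0$, then Lemma~\ref{maslov} gives $s(a)s(b)s(c)=1$, which is false. Otherwise the three Lagrangians share a line, and
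\[
\ell^-(a)=\ell^+(b),\qquad \ell^-(b)=\ell^+(c),\qquad \ell^-(c)=\ell^+(a).
\]
These three lines have pairwise different colours, which is impossible.

Finally $s(-g)=\chi(-1)s(g)$. So for $r\equiv1\pmod4$ we have $B=-B$, and $B$ passes to the simple quotient.
\end{proof}

\section{Global sets}\label{s:global}

\setcounter{thm}{0}

Each group $L$ in Theorem~\ref{main} is the central quotient of one of the following groups $G$. Here $V$ has dimension $n$ over a finite field $\F$.
\begin{itemize}
\item[(a)] $SL(V)$.
\item[(b)] $SU(V)$, $\Omega(V)$, or $Sp(V)$ in odd characteristic, where the form $\ip{\cdot}{\cdot}$ (the polar form, for $\Omega$) is non-degenerate.
\item[(c)] The stabiliser in $\Omega^+(V)$ of a non-singular vector $e$, in characteristic $2$. This group is $Sp(n-2,\F)$.
\item[(d)] $\mathrm{Alt}(n)$.
\end{itemize}
Put $N=|V|$, or $N=n$ in case (d). Then $P(L)\le N$. We treat the four cases together by the following conventions.

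In (a) there are two kinds of vectors, the elements of $V$ and those of $V^*$. Only vectors of the same kind are added, a subspace is the sum of a subspace of each kind, and $\ip{\cdot}{\cdot}$ is the natural pairing.

In (c) every subspace contains $e$, and dimension, bases and independence are taken modulo $e$.

In (d) vectors are points and subspaces are subsets. Independent means distinct, a non-zero combination of a tuple is one of its entries, and all conditions on inner products are void.

Throughout, $n\to\infty$ and all estimates are uniform in $\F$. \emph{Bounded} means bounded independently of $n$ and $\F$. A subspace of bounded dimension has $N^{o(1)}$ vectors and $N^{o(1)}$ subspaces. We use Witt's theorem and the usual count of points on quadrics in the following form (see \cite[Chapter 2]{KL}).

\begin{itemize}
\item[(W1)] An injective linear map on a subspace of bounded dimension which preserves the forms (and fixes $e$ in case (c)) is induced by an element of $G$.
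\item[(W2)] Fix an independent tuple of bounded length. There are $N^{o(1)}$ ways to prescribe the inner products of a vector with this tuple (and with $e$) and its norm, if the form has one. Up to a factor $1+O(N^{-1/3})$, each prescription is met by the same number of vectors independent of the tuple.
\end{itemize}

Let $G_U$ be the pointwise stabiliser of a subspace $U$ of bounded dimension. A \emph{restriction} with domain $U$ is a coset $\rho=hG_U$, which we identify with the map $h|_U$. We put $\dim\rho=\dim U$. By (W1) and (W2) the density of $\rho$ in $G$ is $N^{-\dim\rho+o(1)}$.

A non-empty set $A\subseteq\rho$ is \emph{$(K,d)$-global} if its density in every extension of $\rho$ of dimension at most $\dim\rho+d$ is at most $K$ times its density in $\rho$. This property is preserved by translations and by inversion.

\begin{lem}\label{qr}
If $\dim U$ is bounded, then $k(G_U)\ge N^{1/3}$ for large $n$.
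\end{lem}

\begin{proof}
If $U$ is non-degenerate, or in case (d), then $G_U$ is a quasisimple classical or alternating group. In that case $k(G_U)\ge N^{1/2-o(1)}$ by \cite{LS,Ra}.

In general choose a tuple $x$ with $U\oplus\langle x\rangle$ non-degenerate, and let $O$ be its $G_U$-orbit. It suffices to show that the subgroups $G_{U+\langle w\rangle}$, $w\in O$, generate $G_U$.

If $x',x''\in O$ are jointly independent modulo $U$, then by (W2) some $w\in O$ is orthogonal to both and independent of them. By (W1) an element of $G_{U+\langle w\rangle}$ maps $x'$ to $x''$. Any two members of $O$ are independent of a third. So our subgroups generate a group which is transitive on $O$ and contains the stabiliser of $x$.
\end{proof}

For a function $f$ on $G_U$ let $f^{\le C}$ be its orthogonal projection onto the span of the matrix coefficients of the irreducible representations of $G_U$ of degree at most $N^C$. Functions on a coset of $G_U$ are treated by translation. Norms are taken with respect to the uniform probability measure. The next result is proved in the Appendix.

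\begin{prop}\label{level}
There is a function $d(C,t)\ge1$, increasing in both variables, such that the following holds for fixed $C,t,\eta>0$ and large $n$. Let $\dim\rho\le t$, and let $A\subseteq\rho$ be $(K,d(C,t))$-global of density $\alpha\ge N^{-C}$. Then $f=1_A/\alpha$ satisfies $\|f^{\le C}\|_2\le KN^\eta$.
\end{prop}

\begin{cor}\label{mix}
Let $\sigma_i:Y_{i-1}\to Y_i$ $(i=1,2,3)$ be bijective restrictions of dimension at most $t$, with $Y_3=Y_0$ and composite the identity. If each $A_i\subseteq\sigma_i$ has density at least $N^{-3}$ and is $(N^{1/50},d(10,t))$-global, then $1\in A_3A_2A_1$ for large $n$.
\end{cor}

\begin{proof}
After translating, we may assume that all $A_i$ lie in $H=G_{Y_0}$. Let $f_i$ be their normalised indicators. As in Gowers' argument, an irreducible representation of degree $D$ contributes at most $D^{-1/2}\prod_i\|f_i'\|_2$ to $f_3*f_2*f_1(1)$, where $f_i'$ is the corresponding component of $f_i$.

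The trivial representation contributes $1$. By Lemma~\ref{qr} and Proposition~\ref{level}, the others with $D\le N^{10}$ contribute at most $N^{-1/6+3/50+o(1)}$ in total. The rest contribute at most $N^{-5}N^{9/2}$.
\end{proof}

The following lemma says that a global set keeps its density under a sufficiently random extension.

\begin{lem}\label{check}
Fix $s,t$, $\eta>0$ and $0<\delta<1/3$. Let $\dim\pi\le t$, and let $A\subseteq\pi$ be $(N^\eta,d(s+3,t))$-global of density at least $N^{-3}$. Let $\tau=(a,b)$ be a random pair of $s$-tuples of vectors such that
\begin{itemize}
\item[\rm(i)] each non-zero combination of $a$, and each one of $b$, takes any given value with probability at most $N^{-\delta}$;
\item[\rm(ii)] any $j\ge1$ independent combinations of the pairs $(a_l,b_l)$ take any given value with probability at most $N^{-j-\delta}$.
\end{itemize}
Call $\tau$ \emph{admissible} if $a\mapsto b$ extends $\pi$ to a restriction $\pi\cap\tau$ of dimension $\dim\pi+s$. Say that an admissible $\tau$ \emph{fails} if the density of $A$ in $\pi\cap\tau$ is less than half its density in $\pi$. Then the probability that $\tau$ is admissible and fails is at most $N^{2\eta-\delta/2+o(1)}$.
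\end{lem}

\begin{proof}
Write $\int$ for integration over this event, and let $u_\tau$ be the indicator of $\pi\cap\tau$, normalised to have mean $1$ on $\pi$. Put $\psi=\int(u_\tau-1)$, and let $f$ be the normalised indicator of $A$. The probability in question is at most $2|\ip f\psi|$.

Each $u_\tau$ is a matrix coefficient of a permutation representation of degree at most $N^s$, so $\psi=\psi^{\le s}$. By Proposition~\ref{level} it suffices to prove that
\begin{equation}\label{psi}
\|\psi\|_2^2=\iint\bigl(\ip{u_\tau}{u_{\tau'}}-1\bigr)\le N^{-\delta+o(1)}.
\end{equation}

Let $U$ be the domain of $\pi$. Call $(\tau,\tau')$ \emph{generic} if $a,a'$ are jointly independent modulo $U$ and $b,b'$ are jointly independent modulo $\pi U$. Let $\Gamma$ be the additive group of possible matrices of inner products $\ip a{a'}$, so that $|\Gamma|=N^{o(1)}$.

For a generic pair, (W1) and (W2) show that $\ip{u_\tau}{u_{\tau'}}$ equals $(1+O(N^{-1/3}))|\Gamma|$ if $\ip a{a'}=\ip b{b'}$, and is zero otherwise. Thus
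\[
\ip{u_\tau}{u_{\tau'}}-1=\sum_{1\ne\gamma\in\widehat\Gamma}\gamma\bigl(\ip a{a'}-\ip b{b'}\bigr)+O(N^{-1/3+o(1)}).
\]

By (i) the non-generic pairs have measure at most $N^{-\delta+o(1)}$. If $\pi\cap\tau\cap\tau'$ is non-empty of dimension $\dim\pi+2s-j$, then $\ip{u_\tau}{u_{\tau'}}=N^{j+o(1)}$. For $j\ge1$ and given $\tau$, this forces $j$ independent combinations of the pairs of $\tau'$ to take one of $N^{o(1)}$ values. By (ii) that has probability at most $N^{-j-\delta+o(1)}$. So we may use the displayed formula for all pairs, at a cost of $N^{-\delta+o(1)}$.

A character $\gamma$ given by a matrix of rank $j\ge1$ depends on $j$ combinations of $\tau$ and $j$ combinations of $\tau'$. As a function of these it is a Hadamard matrix of order $N^{2j}$, which has norm $N^j$. By (ii) the two marginal measures have squared $\ell^2$-norm at most $N^{-j-\delta}$. Hence $|\iint\gamma|\le N^{-\delta}$, and \eqref{psi} follows.
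\end{proof}

We also need two simple ways of regularising a set.

\begin{lem}\label{pieces}
Given $C,\theta,t_0>0$ and a function $\Phi$, there is $T\ge1$ such that the following holds for large $n$. Let $\dim\rho_0\le t_0$ and let $A\subseteq\rho_0$ have density at least $N^{-C}$. Then at least half of $A$ is a disjoint union of \emph{pieces}. Each piece lies in an extension $\rho$ of $\rho_0$ with $\dim\rho\le T$, has density at least $N^{-C}/2$ in $\rho$, and is $(N^\theta,\Phi(\dim\rho))$-global there.
\end{lem}

\begin{proof}
Suppose that a set $A'$ containing more than half of $A$ is still uncovered. Start with $\rho=\rho_0$. As long as $A'\cap\rho$ is not global, pass to an extension witnessing this. Each step multiplies the density by $N^\theta$, so there are at most $(C+1)/\theta$ steps. Remove the final set $A'\cap\rho$ as a piece and repeat.
\end{proof}

\begin{lem}\label{cores}
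Let $A$ be a disjoint union of pieces whose restrictions have dimension at most $T$, and let $U(h)$ be the domain belonging to the piece of $h$. Given $\delta>0$, there are subspaces $X,Z$ (the \emph{cores}) and a union of pieces $A'$ with $|A'|\ge N^{-2T\delta}|A|$ such that $X\le U(h)$ and $Z\le hU(h)$ for all $h\in A'$. Moreover, for uniformly random $h\in A'$,
\[
\Pr(v\in U(h))\le N^{-\delta}\quad(v\notin X),\qquad \Pr(v\in hU(h))\le N^{-\delta}\quad(v\notin Z).
\]
\end{lem}

\begin{proof}
Put $A'=\{h\in A:X\le U(h),\ Z\le hU(h)\}$, where $X,Z$ are chosen to maximise $|A'|N^{\delta(\dim X+\dim Z)}$.
\end{proof}

\section{Product decompositions in large rank}\label{s:main}

\setcounter{thm}{0}

We now prove Theorem~\ref{main}. We may assume that $\varepsilon<1/2$. Fix $g\in G$ and signs $\nu_1,\nu_2,\nu_3$. Put $\kappa=1-\varepsilon$ if the signs are all equal, and $\kappa=\frac12-\varepsilon$ otherwise. Let $B\subseteq G$ have density at least $N^{-\kappa}$. With $g_1=g_2=1$ and $g_3=g^{-1}$, we must find $h_i\in g_iB^{\nu_i}$ such that $h_3h_2h_1=1$.

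Indices are taken modulo $3$. It helps to picture a triangle in which $h_i$ is the edge from vertex $i-1$ to vertex $i$. We choose a random global piece on each edge, and extend the three restrictions until every vector in their domains returns to itself after going round the triangle. Corollary~\ref{mix} then applies. A second, finer family of pieces is used to show that the extension keeps the sets dense.

\subsubsection*{Coarse and fine pieces}

Put $\theta=\varepsilon/100$. Apply Lemma~\ref{pieces} to $B\subseteq G$ with $C=1$ and $\Phi(t)=9t+d(10,9t)$. Keep the pieces of the most popular dimension $t\le T$ (in case (a) we fix the dimension of each kind). Then apply Lemma~\ref{cores} with $\delta=\theta/2T$. This gives a union $B_1$ of \emph{coarse pieces}, with domains $U(h)$ and cores $X,Z$, such that $|B_1|\ge N^{-\theta-o(1)}|B|$.

The map $h\mapsto g_ih^{\nu_i}$ carries pieces and cores to edge $i$. The cores become $(X_i,Z_i)=(X,g_iZ)$ if $\nu_i=1$, and $(Z,g_iX)$ if $\nu_i=-1$. Put
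\[
D_i=Z_i+X_{i+1},\qquad D=D_1+D_2+D_3+gD_3.
\]

Let $\eta=\delta/100$. Subdivide each coarse piece according to the restriction of $h$ to $U(h)+D+h^{-1}D$. Discard the parts whose density is less than half that of the piece; this loses at most half of it. To each remaining part apply Lemma~\ref{pieces} with $C=2$, with $\eta$ in place of $\theta$, and with $\Phi(t')=d(4T+3,t')$. Let $T'$ be the resulting bound. Fix the dimensions as before and apply Lemma~\ref{cores} with $\delta'=\eta/2T'$.

We obtain \emph{fine pieces}, with domains $\hat U(h)$ and cores $\hat X,\hat Z$. Both cores contain $D$. The elements $h$ with $h\hat X\cap\hat Z\ne0$ have density at most $N^{-1+o(1)}$ in $G$, and we discard their pieces. The remaining set $B_2$ has $|B_2|\ge N^{-\eta-o(1)}|B_1|$.

For each fine piece choose a basis of $\hat U(h)$ consisting of a fixed basis of $\hat X$, the preimage under $h$ of a fixed basis of $\hat Z$, and some further vectors. This identifies $\hat U(h)$ with a fixed coordinate space $E=E_\ts\oplus E_\tg\oplus E_\tf$. (The symbols stand for fixed source, fixed target and free.)

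The \emph{data} of $h$ on a subspace $J\le E$ are the vectors of $\hat U(h)$ indexed by $J$, together with their images under $h$. Let $P_J(h)$ be the proportion of elements of $B_2$ having the same data on $J$ as $h$, and put
\[
\varphi_h(J)=\dim J+\log_NP_J(h).
\]
The data determine a restriction of dimension $\dim J$, so $\varphi_h(J)\le\lambda:=\kappa+2\theta$.

The data on $J$ and on $J'$ determine those on $J+J'$. Summing over their values shows that the mean of $P_JP_{J'}/(P_{J+J'}P_{J\cap J'})$ on $B_2$ is at most $1$. By Markov's inequality, all but a proportion $N^{-\eta+o(1)}$ of the $h\in B_2$ satisfy
\begin{equation}\label{super}
\varphi_h(J)+\varphi_h(J')\le\varphi_h(J+J')+\varphi_h(J\cap J')+\eta\qquad\text{for all }J,J'.
\end{equation}

For $S\subseteq\{\ts,\tg,\tf\}$ say that $J$ has \emph{type} $S$ if $J=J_\ts\oplus J_\tg\oplus J_\tf$, where
\[
J_\ts\le E_\ts,\qquad J_\tg\le E_\tg,\qquad J_\tf\cap(E_\ts\oplus E_\tg)=0,
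\]
and the summands with index outside $S$ are zero. The maximum of $\varphi_h$ over the subspaces of type $S$ lies in $[0,1]$.

By the pigeonhole principle there are numbers $\varphi(S)$ and a union $B_3$ of fine pieces, with $|B_2|=O(|B_3|)$, such that every $h\in B_3$ satisfies \eqref{super} and has these eight maxima in the intervals $[\varphi(S)-\eta,\varphi(S)]$. For random $h\in B_3$ and $J$ of type $S$ it follows that
\begin{equation}\label{data}
\Pr(\text{the data on $J$ take a given value})\le N^{\varphi(S)-\dim J+o(1)}.
\end{equation}

All of this is carried to edge $i$, with $\ts$ and $\tg$ interchanged if $\nu_i=-1$. We write $\varphi_i(S)$ for the resulting numbers. The next lemma is a form of Shearer's inequality, and it is the place where we use that the three sets come from the same $B$.

\begin{lem}\label{budget}
If $m\ge1$ and each symbol lies in at most $m$ of the sets $S_1,S_2,S_3$, then $\sum_i\varphi_i(S_i)\le m(1-\varepsilon/2)$.
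\end{lem}

\begin{proof}
Fix $h\in B_3$ and subspaces $J_i$ attaining the three relevant maxima. Then $\sum\varphi_i(S_i)\le\sum\varphi_h(J_i)+3\eta$.

Suppose that the signs are equal. For $m\ge3$ use $\varphi_h\le\lambda$. For $m=1$ the sum of the $J_i$ is direct, and \eqref{super} gives $\sum\varphi_h(J_i)\le\lambda+2\eta$. For $m=2$ every symbol is missing from some $S_i$, so $J_1\cap J_2\cap J_3=0$. Hence
\[
\sum\varphi_h(J_i)\le\varphi_h(J_1+J_2)+\varphi_h((J_1\cap J_2)+J_3)+2\eta\le2\lambda+2\eta.
\]

If the signs are not equal, then $\lambda=\frac12-\varepsilon+2\theta$, and the bound $3\lambda$ suffices for $m\ge2$. For $m=1$, either some $S_i$ is empty, or one of them is $\{\tf\}$ and its subspace meets the others trivially. In both cases $\sum\varphi_h(J_i)\le2\lambda+\eta$.
\end{proof}

\subsubsection*{Matching the inner products}

Choose $h_i\in g_iB_3^{\nu_i}$ uniformly and independently. Let $\hat U_i$ be the domain of the fine restriction $\pi_i$ of $h_i$, and let $\hat X_i,\hat Z_i$ be the fine cores on edge $i$. Put $C_i=\hat Z_i\cap\hat X_{i+1}$. By the choice of $D$ we have $D_i\le C_i$. By Lemma~\ref{cores} and independence,
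\begin{equation}\label{gen}
h_i\hat U_i\cap\hat U_{i+1}=C_i\qquad\text{for all }i
\end{equation}
with probability at least $1-N^{-\delta'+o(1)}$.

For $c\in C_{i+1}$ the vectors $h_{i-1}c$ and $h_{i+1}^{-1}c$ are determined by $\pi_{i-1}$ and $\pi_{i+1}$. A solution of our equation must map the first to the second along edge $i$. This requires that
\begin{equation}\label{compat}
\ip u{h_{i-1}c}=\ip{h_iu}{h_{i+1}^{-1}c}\qquad(u\in\hat U_i,\ c\in C_{i+1},\ i=1,2,3).
\end{equation}

\begin{lem}\label{gram}
Condition \eqref{compat} holds with probability at least $N^{-o(1)}$.
\end{lem}

\begin{proof}
In case (d) there is nothing to prove. The chosen basis of $\hat U_i$ consists of fixed vectors with random images $p_i$, random vectors $r_i$ with fixed images, and random vectors $v_i$ with random images $w_i$.

If $u=h_i^{-1}c'$ with $c'\in C_i$, then the equation for $(i,u,c)$ is equivalent to the one for $(i-1,c,c')$. So it is enough to let $c$ run through a basis of $C_{i+1}$, and to let $u$ run through a basis of $\hat X_i$, the $v_i$, and the preimage of a basis of a fixed complement to $C_i$ in $\hat Z_i$. In case (a) we keep only pairs $u,c$ of opposite kinds.

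Let $\chi$ be a non-trivial additive character of $\F$, invariant under the involution in the unitary case. The probability we want is the average of $\E\chi(\Lambda)$ over the $N^{o(1)}$ linear combinations $\Lambda$ of the differences of the two sides of these equations. It suffices to show that $|\E\chi(\Lambda)|\le N^{-\varepsilon/4+o(1)}$ when the coefficients are not all zero.

Up to factors of modulus one which depend on a single $h_i$, the function $\chi(\Lambda)$ is a product of three factors, one for each vertex. The factor at vertex $i$ is $\chi$ applied to a combination of the inner products of $(p_i,w_i)$ with $(r_{i+1},v_{i+1})$. Its matrix of coefficients has the form
\[
M_i=\begin{pmatrix}\alpha_i&\beta'_{i+1}\\ \beta_i&0\end{pmatrix}.
\]
Both $\beta_i$ and $\beta_i'$ record the coefficients of the equations in which $u$ is one of the $v_i$. They have the same rank $j_i$ and involve the same $j_i$-dimensional subspace of $E_\tf$. The remaining equations contribute independently to the $\alpha_i$, because we removed the duplicates. So the $M_i$ are not all zero.

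We have $\mathrm{rank}\,M_i\ge j_i+j_{i+1}$. Put $l_i=1$ if this inequality is strict and $l_i=0$ otherwise. If $l_i=0$, then $\alpha_i=R\beta_i+\beta'_{i+1}R'$ for some matrices $R,R'$. We can then make $\alpha_i$ zero by adding combinations of the $p_i$ to the $w_i$ and combinations of the $r_{i+1}$ to the $v_{i+1}$.

Adding an element of $E_\ts$ to an element of $E$ changes the source vector only by a constant, and adding an element of $E_\tg$ changes the image only by a constant. These constants affect only the factors depending on a single $h_i$. So the changes at different vertices do not interfere. Their effect is to replace the subspace of $E_\tf$ on edge $i$ by another $j_i$-dimensional subspace meeting $E_\ts\oplus E_\tg$ trivially.

Put $m=\sum(j_i+l_i)\ge1$ and define $S_i$ by
\[
\tf\in S_i\iff j_i>0,\qquad \ts\in S_i\iff l_i+j_{i+1}>0,\qquad \tg\in S_i\iff l_{i-1}+j_{i-1}>0.
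\]
Each symbol lies in at most $m$ of these sets. The three factors depend on $h_i$ only through its data on a subspace $J_i$ of type $S_i$. These data consist of a tuple $\xi_i$ of random source vectors and a tuple $\zeta_i$ of random images, with $\dim J_i+j_i$ vectors in all. By \eqref{data} the law of $(\xi_i,\zeta_i)$ has density at most $N^{\varphi_i(S_i)+j_i+o(1)}$ with respect to the uniform probability measure.

Let $T_i(\xi_i,\zeta_i)$ be this density multiplied by the conditional mean of the factor depending on $h_i$ alone. Let $K_i(\zeta_i,\xi_{i+1})$ be the factor at vertex $i$. Regard these as kernels of operators between $L^2$-spaces of uniform probability measures. Then $\E\chi(\Lambda)=\mathrm{tr}(T_1K_1T_2K_2T_3K_3)$, and
\[
\|T_i\|_{HS}^2\le N^{\varphi_i(S_i)+j_i+o(1)},\qquad \|K_i\|^2=N^{-\mathrm{rank}\,M_i}\le N^{-j_i-j_{i+1}-l_i}.
\]
Hence $|\E\chi(\Lambda)|^2\le N^{\sum\varphi_i(S_i)-m+o(1)}$, which is at most $N^{-\varepsilon/2+o(1)}$ by Lemma~\ref{budget}.
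\end{proof}

\subsubsection*{Closing the triangle}

Let $\rho_i$ be the coarse restriction of $h_i$, with domain $U_i$. Let $x_i$ be a basis of a complement to $X_i\oplus h_i^{-1}Z_i$ in $U_i$, chosen to depend only on the coarse piece, and put $y_i=h_ix_i$. Let $z_i$ be uniformly random tuples of the same length (and kinds) as $x_i$, independent of each other and of the $h_i$.

Say that the $z_i$ \emph{fit} if each $z_i$ has the same Gram matrix and norms as $x_i$, and
\begin{equation}\label{fit}
\ip{z_i}{h_{i+1}u}=\ip{y_i}u\quad(u\in\hat U_{i+1}),\qquad
\ip{z_i}u=\ip{x_i}{h_{i-1}u}\quad(u\in\hat U_{i-1}).
\end{equation}
If \eqref{gen} holds, these two prescriptions overlap only on $C_{i+1}$, and there they agree by \eqref{compat}. By (W2) and Lemma~\ref{gram}, the event $\mathcal E$ that \eqref{gen} and \eqref{compat} hold and the $z_i$ fit has probability at least $N^{-o(1)}$.

Let $c$ run through a fixed basis of $D_{i+1}$, and define $\tau_i=(a,b)$ by
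\[
a=(h_{i-1}c,\ y_{i-1},\ z_{i+1}),\qquad b=(h_{i+1}^{-1}c,\ z_{i-1},\ x_{i+1}).
\]
These tuples have a fixed length $s\le4t$, and $a$, $b$, $h_i$ are independent random variables.

On $\mathcal E$ the map $\pi_i$ together with $a\mapsto b$ preserves the forms. Inner products with $\hat U_i$ are preserved by \eqref{compat} and \eqref{fit}. Those within each of the three parts are clearly preserved, as are the norms. For the others \eqref{fit} gives
\begin{align*}
\ip{y_{i-1}}{h_{i-1}c}&=\ip{x_{i-1}}c=\ip{z_{i-1}}{h_{i+1}^{-1}c},\\
\ip{z_{i+1}}{h_{i-1}c}&=\ip{y_{i+1}}c=\ip{x_{i+1}}{h_{i+1}^{-1}c},\\
\ip{z_{i+1}}{y_{i-1}}&=\ip{y_{i+1}}{x_{i-1}}=\ip{x_{i+1}}{z_{i-1}}.
\end{align*}

\begin{lem}\label{spread}
Each $\tau_i$ satisfies (i) and (ii) of Lemma~\ref{check} with $\delta/2$ in place of $\delta$.
\end{lem}

\begin{proof}
(i) By symmetry we consider only $a$. A combination involving $z_{i+1}$ is uniformly distributed. Any other has the form $v=h_{i-1}c+y$, where $c\in D_{i+1}$ is fixed and $y$ is a fixed combination of $y_{i-1}$. Probabilities on $B_3$ exceed those on $B_1$ by a factor of at most $N^{\eta+o(1)}$, so we estimate them on $B_1$.

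If $c\notin X_{i-1}$, then $c\in U_{i-1}$ with probability at most $N^{-\delta}$. In a coarse piece with $c\notin U_{i-1}$, globalness shows that $v$ takes a given value with probability at most $N^{\theta-1+o(1)}$.

If $c\in X_{i-1}$, then on $B_3$ the vector $v$ lies in $h_{i-1}U_{i-1}$ and not in $Z_{i-1}$. By Lemma~\ref{cores} a given vector has this property with probability at most $N^{-\delta}$.

(ii) Let $I_0\oplus I_1\oplus I_2$ be the coordinate space indexing the three parts of $\tau_i$, and let $J$ be a subspace of dimension $j\ge1$. Put
\[
J_0=J\cap I_0,\qquad J_1=J\cap(I_0\oplus I_1),\qquad J_2=J\cap(I_0\oplus I_2).
\]
Then $\dim J_1+\dim J_2\le j+\dim J_0$. Let $q_1$ and $q_2$ be the largest probabilities of a value of $a$ on $J_1$ and of $b$ on $J_2$. As the $z$'s are uniform, a value of $\tau_i$ on $J$ has probability at most
\[
N^{-(j-\dim J_1)}q_1\cdot N^{-(j-\dim J_2)}q_2\le N^{-j+\dim J_0}q_1q_2.
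\]

If $J_1=J_2=0$, the left-hand side is $N^{-2j}$. If $J_0=0$ but $J_1$ or $J_2$ is non-zero, then $q_1q_2\le N^{-\delta/2}$ by (i). If $J_0\ne0$, then \eqref{data} and Lemma~\ref{budget} give
\[
q_1q_2\le N^{\varphi_{i-1}(\{\ts\})+\varphi_{i+1}(\{\tg\})-2\dim J_0+o(1)}\le N^{-\dim J_0-\varepsilon/2+o(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{main}]
By Lemma~\ref{spread}(i), with probability at least $1-N^{-\delta/2+o(1)}$ the tuple $a$ is independent modulo $\hat U_i$ and $b$ is independent modulo $h_i\hat U_i$. If $\mathcal E$ also holds, then $\tau_i$ is admissible for $\pi_i$ by (W1). By Lemma~\ref{check}, the probability that $\tau_i$ is admissible and fails for the fine piece of $h_i$ is at most $N^{2\eta-\delta/4+o(1)}$.

For admissible $\tau_i$ let $\sigma_i$ be the restriction which agrees with $h_i$ on $U_i+D_{i-1}+h_i^{-1}D_i$ and maps $a$ to $b$. Then $\pi_i\cap\tau_i\subseteq\sigma_i\subseteq\rho_i$. Call $\sigma_i$ \emph{light} if the density of the coarse piece in $\sigma_i$ is less than $N^{-\theta}$ times its density in $\rho_i$.

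Fix $\tau_i$. Call a fine piece \emph{bad} if $\tau_i$ is admissible and does not fail for it, but its $\sigma_i$ is light. Let $A\subseteq\rho$ be a coarse piece containing a bad piece. The distinct $\sigma_i$ arising from $A$ are disjoint subsets of $\rho\cap\tau_i$, which has size $N^{-s+o(1)}|\rho|$. So the light ones contain at most $N^{-\theta-s+o(1)}|A|$ elements of $A$. Each bad piece $A'\subseteq A$ supplies at least $N^{-s-o(1)}|A'|$ of these elements. Hence the bad pieces contain at most $N^{-\theta+o(1)}|B_1|$ elements in all, and $h_i$ lies in one with probability at most $N^{-\theta+\eta+o(1)}$.

All these exceptional probabilities are bounded by a fixed negative power of $N$, whereas $\Pr(\mathcal E)\ge N^{-o(1)}$. So there is an outcome in which all three $\sigma_i$ exist and none is light.

The map $\sigma_i$ takes $Y_{i-1}$ onto $Y_i$, where
\[
Y_i=D_i+h_iD_{i-1}+h_{i+1}^{-1}D_{i+1}+\langle y_i,\ x_{i+1},\ z_{i-1}\rangle
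\]
has dimension at most $9t$. The composite round the triangle is the identity, because the $Y_i$ are spanned by the cycles
\[
c\mapsto h_{i+1}c\mapsto h_i^{-1}c\mapsto c\quad(c\in D_i),\qquad x_i\mapsto y_i\mapsto z_i\mapsto x_i.
\]

Let $A_i$ be the intersection of $\sigma_i$ with the coarse piece of $h_i$. As $\sigma_i$ is not light, $A_i$ has density at least $N^{-3}$ in $\sigma_i$, and by the choice of $\Phi$ it is $(N^{2\theta},d(10,9t))$-global. Corollary~\ref{mix} gives $1\in A_3A_2A_1$, that is, $g\in B^{\nu_3}B^{\nu_2}B^{\nu_1}$. Since $P(L)\le N$, the theorem follows.
\end{proof}

\section{Additional remarks}\label{s:rem}

\setcounter{thm}{0}

Theorem~\ref{main} has no analogue for three unrelated sets. To see this we adapt the construction in \cite{Ke2}. Let $G=SL(3m,2)$, let $\Psi$ be an $m$-dimensional subspace of $V^*$, and fix a vector $x$ on which $\Psi$ does not vanish. Let $S$ be the set of vectors agreeing with $x$ on $\Psi$, and put
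\[
A_1=\{g:gx\in S\},\qquad A_2=\{g:gS\cap S=\emptyset\},\qquad A_3=A_1^{-1}.
\]
Then $1\notin A_3A_2A_1$, and $A_1,A_3$ have density at least $2^{-m}$. The set $A_2$ contains every $g$ with $\psi\circ g=\psi'$ for some non-zero $\psi,\psi'\in\Psi$ satisfying $\psi(x)=0$ and $\psi'(x)=1$. By inclusion--exclusion it has density at least $(\frac14-o(1))2^{-m}$. So all three densities are at least a constant multiple of $P(G)^{-1/3}$.

Theorem~\ref{main} also sharpens the Waring type theorem of \cite{NP} in large rank. Fix non-trivial words $w_1,\dots,w_j$. For a simple classical group $L$ of rank $r$ over $\F_q$, let $\overline w(L)$ be the intersection of their sets of values. Propositions 1.2, 1.7 and 1.8 of \cite{NP} give $|\overline w(L)|\ge|L|/q^{(1/4+o(1))r}$, and $P(L)\ge q^r$. Hence the exponent $r/13$ in \cite[Theorem 3]{NP} can be replaced as follows.

\begin{cor}
Let $\varepsilon>0$ and let $r$ be large in terms of $\varepsilon$ and the words. If $W\subseteq\overline w(L)$ and $|W|\ge|\overline w(L)|/q^{(3/4-\varepsilon)r}$, then $W^3=L$. \hfill$\square$
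\end{cor}

Our methods leave two natural problems open.

\begin{question}
Is there a constant $C$ such that, for $L$ alternating or classical of large rank, $|B|\ge C|L|/P(L)$ implies $B^3=L$?
\end{question}

\begin{question}
What is the order of magnitude of $\alpha(PSL(2,p))$ for prime $p$?
\end{question}

The construction of Section~\ref{s:small} needs a subfield of index $3$. It shows that any improvement of Gowers' exponent for $PSL(2,p)$ must use some property of the field other than its size.

\section{Appendix: proof of Proposition~\ref{level}}

\setcounter{thm}{0}

We may assume that $\rho=H=G_U$. We must show that
\begin{equation}\label{goal}
|\ip{1_A}\phi|\le\alpha KN^\eta\|\phi\|_2\qquad\text{whenever }\phi=\phi^{\le C}.
\end{equation}

\subsubsection*{The alternating group}

A function on $\mathrm{Sym}(m)$ has degree at most $j$ if it is a combination of indicators of restrictions of dimension at most $j$. By \cite[Theorem 1.6]{FKLM} there is an absolute constant $c_1$ with the following property. Suppose that a set has density at most $\beta\le1/10$ in every restriction of dimension at most $2j$, and that $m\ge2^{c_1j^3}\log^{c_1j}(1/\beta)$. Then the projection of its indicator onto the functions of degree at most $j$ has squared norm at most $2^{c_1j^4}\beta^2\log^{c_1j}(1/\beta)$.

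The irreducible representations of $H=\mathrm{Alt}(m)$ of degree at most $n^C$ come from partitions with first part at least $m-j$, where $j$ depends only on $C$ \cite{Ra}. So $\phi$ extends to a function of degree at most $j$ on $\mathrm{Sym}(m)$ with the same norm. Taking $\beta=K\alpha$ gives \eqref{goal}. If $K\alpha>1/10$, then \eqref{goal} follows from the Cauchy--Schwarz inequality.

\subsubsection*{The classical groups}

Let $M$ be the space of all matrices of a given shape over $\F$. A function on $M$ has \emph{degree at most $j$} if it is a combination of characters $X\mapsto\chi(\mathrm{tr}\,XR)$ with $\mathrm{rank}\,R\le j$. A \emph{$j$-restriction} of $M$ prescribes the action of $X$ on a space of column vectors and on a space of row vectors, of total dimension $j$.

We use two known results. The first is \cite[Theorem 1.14]{EKL}, summed over the degrees; it builds on \cite{ElKL}.

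\begin{prop}\label{ekl}
Let $\ell\ge2$ be a power of $2$. If a subset of $M$ has density at most $\beta$ in every $j$-restriction, then the projection of its indicator onto the functions of degree at most $j$ has squared norm at most $|\F|^{O_{j,\ell}(1)}\beta^{2-2/\ell}$. \hfill$\square$
\end{prop}

The second follows from the bounds of Guralnick, Larsen and Tiep \cite[\S1]{GLT} for the degree of a character in terms of its level.

\begin{prop}\label{glt}
For every $C'$ there is $j$ such that, for large $m$, each irreducible representation of $SL(m,\F)$ of degree at most $|\F|^{C'm}$ occurs in the permutation representation on $j$-tuples of vectors. \hfill$\square$
\end{prop}

Choose a non-degenerate subspace $Y\ge U$ of bounded dimension such that $Y^\perp=V_1\oplus V_2$, with $V_1,V_2$ totally singular of dimension $m$. (In case (a), $V_2=V_1^*$.) Then $N\le|\F|^{3m}$ for large $n$.

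Let $S=SL(V_1)\le G_Y$, acting dually on $V_2$. Let $Q_1,Q_2$ be the unipotent radicals of the stabilisers of $V_1,V_2$ in $G_Y$; in case (a) they are trivial. The set $\Sigma(Y)=Q_1SQ_2$ has unique factorisation and has density $N^{-o(1)}$ in $G_Y$.

In cases (b) and (c), $Q_i$ is the additive group of symmetric, alternating or skew-hermitian matrices. So $X\mapsto X\pm X^*$ gives an $S$-equivariant homomorphism $u_i$ from the $m\times m$ matrices onto $Q_i$. (This fails for symplectic forms in characteristic $2$, which is the reason for case (c).) In case (a) let $u_i$ be trivial.

Let $M$ be the space of $m\times3m$ matrices $(X_1,T,X_2)$. Let $M_1$ be the subset where $\det T=1$, which has density $N^{-o(1)}$. For $x\in H$ define a map $M_1\to H$ by
\[
(X_1,T,X_2)\mapsto x\,u_1(X_1)\,T\,u_2(X_2).
\]
Let $A_x\subseteq M_1$ and $\phi_x$ be the pull-backs of $A$ and $\phi$.

\begin{lem}\label{ext}
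There is $j$, depending only on $C$, such that $\phi_x$ extends to a function $\tilde\phi_x$ of degree at most $j$ on $M$ with $\|\tilde\phi_x\|_2\le\|\phi_x\|_2$.
\end{lem}

\begin{proof}
As a function of $X_i$, $\phi_x$ is a combination of characters whose $S$-orbits have size at most $N^C$. Such a character is given by a matrix $R$, on which $S$ acts as on a sesquilinear form.

If $R$ has rank at least $j_0$, choose $v_1,\dots,v_{j_0}$ such that the functionals $R(v_l,\cdot)$ are independent. The stabiliser of the $v_l$ moves this tuple of functionals to at least $|\F|^{j_0(m-2j_0)}$ tuples. For $j_0=\lceil4C\rceil$ and large $m$ this exceeds $N^C$. So the degree in $X_i$ is less than $j_0$.

For the variable $T$ we argue in the spirit of \cite[Lemma 1.12]{EKL}. Consider the space of matrix coefficients of an irreducible representation of $S$ of degree at most $N^C$. By Proposition~\ref{glt} it contains a non-zero function of $Tv_1,\dots,Tv_{j_1}$, for boundedly many independent vectors $v_l$. Extend this function to all matrices by the same formula, with value zero when the $Tv_l$ are dependent. The extension has degree at most $j_1$ and no larger norm.

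The space is an irreducible $S\times S$-module. So all its elements have extensions of degree at most $j_1$. By Schur's lemma the extension of least norm multiplies norms by a constant, which is therefore at most $1$. By equivariance, extensions belonging to different representations are orthogonal. Apply this extension operator to $\phi_x$ in the variable $T$. The degrees in the three variables add, and the lemma follows.
\end{proof}

\begin{lem}\label{dens}
If $d$ is large in terms of $j$ and $t$, then $A_x$ has density at most $N^{o(1)}K\alpha$ in every $j$-restriction of $M$.
\end{lem}

\begin{proof}
The intersection of a $j$-restriction with $M_1$ is a disjoint union of sets on which each of $X_1,T,X_2$ has prescribed action on at most $j$ column vectors and at most $j$ row vectors. Refine this partition by also prescribing $T^{-1}$ on the vectors that occur in the conditions on $X_1$. Let $\mathcal R$ be one of the resulting parts.

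Choose a non-degenerate $Y'=Y\oplus Y_1\oplus Y_2$ of bounded dimension, with $Y_i\le V_i$, which contains all the vectors occurring in these conditions. Let $X_1',X_2'$ be matrices supported on $Y'^\perp$, and let $T'\in S\cap G_{Y'}$. Then $\mathcal R$ is preserved by the bijection
\[
(X_1,T,X_2)\mapsto(X_1+TX_1'T^{-1},\ TT',\ X_2+X_2'),
\]
where $T$ denotes the action on $V_1\oplus V_2$. The image of the new triple in $H$ is
\[
x\,u_1(X_1)\,T\cdot u_1(X_1')\,T'\,u_2(X_2')\cdot u_2(X_2).
\]

Hence the uniform measure on $\mathcal R$ is carried to an average of uniform measures on two-sided translates of $\Sigma(Y')$. Each translate has density $N^{-o(1)}$ in an extension of $\rho$ of bounded dimension, and in that extension $A$ has density at most $K\alpha$.
\end{proof}

Put $\beta=N^{o(1)}K\alpha$ as in Lemma~\ref{dens}. Averaging over $x\in H$ and using Lemma~\ref{ext} and Proposition~\ref{ekl}, we obtain
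\[
|\ip{1_A}\phi|\le\frac{|M|}{|M_1|}\,\E_x\bigl|\ip{1_{A_x}}{\tilde\phi_x}\bigr|\le N^{o(1)}\beta^{1-1/\ell}\,\E_x\|\phi_x\|_2\le\alpha KN^{C/\ell+o(1)}\|\phi\|_2.
\]
Taking $\ell>2C/\eta$ proves \eqref{goal}, and with it Proposition~\ref{level}. \hfill$\square$

\end{document}
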